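\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\newcommand{\data}{\texttt{data}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title[Removable sets and mean oscillation]{Removable sets for solutions with bounded mean oscillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

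\begin{document}

\subjclass[2020]{35J92, 35J47, 35B60, 31C45}
\keywords{Removable sets, BMO, Campanato spaces, Hausdorff measure, Elliptic systems}

\begin{abstract}
We prove that a closed set is removable for BMO solutions of an equation of $p$-Laplace type if and only if its $(n-p)$-dimensional Hausdorff measure is zero, and for VMO solutions if and only if this measure is $\sigma$-finite on it. Both conditions are sufficient for every elliptic system with $p$-growth. For equations we obtain the corresponding characterization in Morrey--Campanato spaces.
\end{abstract}

\maketitle

\section{Introduction}
The size of the singularities that a solution of an elliptic equation can have is governed by its oscillation. By a theorem of Carleson \cite{ca}, a closed set is removable for harmonic functions of class $C^{0,\alpha}$, $0<\alpha<1$, precisely when its $(n-2+\alpha)$-dimensional Hausdorff measure vanishes. In the linear theory this statement persists for $\alpha\le 0$, once H\"older continuity is replaced by a bound on the mean oscillation. We refer to Kaufman \cite{ka} and Verdera \cite{ve} for analytic functions in BMO and VMO, and to Kr\'al \cite{kr} for constant coefficient operators and Campanato spaces. Here we consider the same question for
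\begin{equation}\label{eq}
-\diver A(x,Du)=0,\qquad u\colon\Omega\subset\R^n\to\R^N,
\end{equation}
where $A$ is measurable in $x$ and has the $p$-growth described in \eqref{A}. The model is
\begin{equation}\label{plap}
-\diver(|Du|^{p-2}Du)=0 .
\end{equation}
Throughout, $\Omega$ is open and bounded, $n\ge2$ and $1<p\le n$. A relatively closed set $E\subset\Omega$ is \emph{removable} for a class of maps defined on $\Omega$ if every member of the class that solves \eqref{eq} in $\Omega\setminus E$ belongs to $W^{1,p}_{\loc}(\Omega)$ and solves \eqref{eq} in $\Omega$. Our main result settles the case $\alpha=0$.

\begin{theorem}\label{T1}
Assume \eqref{A} and let $E\subset\Omega$ be relatively closed.
\begin{itemize}
\item[(i)] For every $N\ge1$, if $\HH^{n-p}(E)=0$ then $E$ is removable for $\BMO_{\loc}(\Omega)$. If $E$ has $\sigma$-finite $\HH^{n-p}$-measure, then $E$ is removable for $\VMO_{\loc}(\Omega)$.
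\item[(ii)] Both conditions are also necessary if $N=1$ and $A$ satisfies the monotonicity condition \eqref{mon}. They are necessary for the system \eqref{plap} for every $N\ge1$.
\end{itemize}
\end{theorem}

For bounded solutions of quasilinear equations, the removable sets are those of zero $p$-capacity \cite{se,hkm}. Classes defined by oscillation were studied by Koskela and Martio \cite{koma} and by Buckley and Koskela \cite{buko}, under conditions on $E$ more restrictive than the vanishing of the critical Hausdorff measure. The sharp condition $\HH^{n-p+\alpha(p-1)}(E)=0$ for H\"older continuous solutions of monotone equations is due to Kilpel\"ainen and Zhong \cite{kizo}; see also \cite{trwa}. To our knowledge, the sufficiency of the critical condition at the endpoint $\alpha=0$ was not known even for the scalar equation \eqref{plap} with $p\ne2$.

The two usual approaches both stop short of this endpoint. If $E$ is covered by balls of radii $r_j$ and $\chi$ is the associated cut-off function, testing with $\chi^pu$ produces the error $\sum_j r_j^{n-p}\log^p(1/r_j)$, because the averages of a BMO function may grow logarithmically. The method of \cite{kizo} uses $u$ as an obstacle and estimates the Riesz measure of the resulting supersolution on balls that meet the contact set. This requires the value of $u$ at a contact point to be close to its other values on the ball, which fails in BMO. It also requires a comparison principle, which systems do not have.

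We keep from \cite{kizo} the aim of bounding the flux generated in each ball by the gauge of that ball, but we reach it without a supersolution. We cover $E$ by as few balls as possible, which forces a packing condition. We then show that the flux across the boundary layer of one ball is bounded by a \emph{sublinear} function of the fluxes of the smaller balls nearby. Induction on the radii gives the required bound. The local estimates use only bounded test functions, so the drift of the averages of $u$ causes no loss. For equations we use concave functions of $u$, as in \cite{boga,kima}. For systems we use the Lipschitz truncation of \cite{acfu,le}, followed by a projection that depends on the cut-off function.

This argument is not specific to BMO. For $0<q<\infty$ and a ball $B$ put
\[
\osc_q(u,B):=\inf_{\xi\in\R^N}\Big(\frac1{|B|}\int_B|u-\xi|^q\dx\Big)^{1/q}.
\]
We call $\omega\colon(0,1]\to(0,\infty)$ a \emph{gauge} if $\omega(r)/r$ is non-increasing and
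\begin{equation}\label{h}
h(r):=r^{n-p}\omega(r)^{p-1}
\end{equation}
is non-decreasing. A gauge may be unbounded near $0$. We write $\HH^h$ for the Hausdorff measure associated with $h$.

\begin{theorem}\label{T2}
Assume \eqref{A}. Let $\omega$ be a gauge, let $E\subset\Omega$ be relatively closed with $\HH^h(E)=0$, and let $u\in L^q_{\loc}(\Omega)$ be a solution of \eqref{eq} in $\Omega\setminus E$ such that
\begin{equation}\label{point}
\limsup_{r\to0}\frac{\osc_q(u,B_r(x))}{\omega(r)}<\infty\qquad\text{for every }x\in E.
\end{equation}
Then $u$ is a solution in $\Omega$ in each of the following cases:
\begin{itemize}
\item[(a)] $N=1$ and $q>p-1$;
\item[(b)] $N\ge1$, $q\ge q_0$ and $\omega(r)/r^{\sigma_0}$ is non-increasing, where $q_0<\infty$ and $\sigma_0\in(0,1)$ depend only on $n,N,p,\nu,L$.
\end{itemize}
\end{theorem}

No monotonicity of $A$ and no uniformity in \eqref{point} are assumed. The converse statements come from a problem with measure data. Let $\kappa\in(0,1)$ be the De Giorgi exponent in \eqref{dg} below, and set $q^*:=n(p-1)/(n-p)$ if $p<n$ and $q^*:=\infty$ if $p=n$. The Campanato classes $\mathcal L^{q,\omega}_{\loc}$ are defined in Section~\ref{ssec:setting}.

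\begin{theorem}\label{T3}
Let $N=1$, assume \eqref{A} and \eqref{mon}, and let $p-1<q<q^*$. Let $\omega$ be a gauge such that $\omega(r)/r^\sigma$ is non-increasing for some $\sigma\in(0,\kappa)$. Let $\mu$ be a non-negative measure supported on a compact set $K\subset\Omega$, with $\mu(B_r)\le h(r)$ for all balls of radius $r\le1$. Then there is $u\in\mathcal L^{q,\omega}_{\loc}(\Omega)$ that solves \eqref{eq} in $\Omega\setminus K$ and satisfies
\begin{equation}\label{flux}
\int_{\Omega\setminus K} A(x,Du)\cdot D\varphi\dx=\mu(K)
\end{equation}
for every $\varphi\in C_c^\infty(\Omega)$ that equals $1$ near $K$.
\end{theorem}

Estimates of this kind are known under stronger structure assumptions; see \cite{kizo} for the H\"older range and Mingione \cite{mi} for BMO and VMO. We include a proof that covers all $1<p\le n$ under \eqref{A} and \eqref{mon} alone. Combining Theorems \ref{T2} and \ref{T3} gives the following.

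\begin{corollary}\label{cor}
Let $A$, $q$ and $\omega$ be as in Theorem \ref{T3}. A relatively closed set $E\subset\Omega$ is removable for $\mathcal L^{q,\omega}_{\loc}(\Omega)$ if and only if $\HH^h(E)=0$. In particular, for $\omega(r)=r^\alpha$ with $-\frac{n-p}{p-1}\le\alpha<\kappa$, the condition is $\HH^{n-p+\alpha(p-1)}(E)=0$.
\end{corollary}

For $\alpha>0$ this is the condition of \cite{kizo}. The new range is $\alpha\le0$. For general systems we prove sufficiency only.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the assumptions and lists the known results that we use. Section~\ref{sec:haus} concerns gauges and coverings. Section~\ref{sec:energy} contains the energy estimates and the proof of Theorem~\ref{T3}. The removability results are proved in Section~\ref{sec:rem}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Assumptions}
The map $A\colon\Omega\times\R^{N\times n}\to\R^{N\times n}$ is measurable in the first variable, continuous in the second, and satisfies
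\begin{equation}\label{A}
A(x,Z)\cdot Z\ge\nu|Z|^p,\qquad |A(x,Z)|\le L|Z|^{p-1},
\end{equation}
with $0<\nu\le L$. Only where stated do we also assume
\begin{equation}\label{mon}
(A(x,Z_1)-A(x,Z_2))\cdot(Z_1-Z_2)\ge0 .
\end{equation}
A \emph{solution} in an open set $U\subset\Omega$ is a map $u\in W^{1,p}_{\loc}(U)$ that satisfies \eqref{eq} in the sense of distributions. We put $\data:=(n,N,p,\nu,L)$.

If $u$ is a solution, $r,\lambda>0$ and $\xi\in\R^N$, then
\begin{equation}\label{scale}
\tilde u(y):=\frac{u(x_0+ry)-\xi}{\lambda}
\end{equation}
is a solution for the field $\tilde A(y,Z):=(r/\lambda)^{p-1}A(x_0+ry,\lambda Z/r)$. This field satisfies \eqref{A} with the same constants.

\subsection{Notation}
Balls are open, and $tB$ is the ball concentric with $B$ whose radius is $t$ times as large. The letter $c$ denotes a positive constant that may change from line to line. We write $1_S$ for the indicator function of $S$ and $\mathcal M$ for the Hardy--Littlewood maximal operator. Integrals with no measure indicated are taken with respect to Lebesgue measure. Target spaces are omitted from the notation for function spaces.

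\subsection{Functional setting}\label{ssec:setting}
A map $u\in L^q_{\loc}(\Omega)$ belongs to $\mathcal L^{q,\omega}_{\loc}(\Omega)$ if for every $\Omega'\Subset\Omega$ there is a constant $c$ such that $\osc_q(u,B_r)\le c\,\omega(r)$ for all balls $B_r\subset\Omega'$ with $r\le1$. The choice $q=1$, $\omega\equiv1$ gives $\BMO_{\loc}(\Omega)$. The subspace $\VMO_{\loc}(\Omega)$ consists of the maps for which $\osc_1(u,B_r)\to0$ as $r\to0$, uniformly for $B_r\subset\Omega'$, for every $\Omega'\Subset\Omega$. The infimum that defines $\osc_q(u,B)$ is attained, and it depends continuously on $u\in L^q(B)$.

We use four known facts.

\smallskip\noindent
(F1) \emph{The John--Nirenberg--Str\"omberg inequality} \cite{st}. For $0<q_1,q_2<\infty$,
\[
\osc_{q_1}(u,B)\le c(n,N,q_1,q_2)\sup_{B'\subset nB}\osc_{q_2}(u,B').
\]
Thus the exponent $1$ in the definitions of $\BMO_{\loc}$ and $\VMO_{\loc}$ can be replaced by any $q\in(0,\infty)$.

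\smallskip\noindent
(F2) \emph{Removability for Sobolev functions.} Let $E$ be relatively closed with $\HH^{n-1}(E)=0$, and let $s\ge1$. If $v\in W^{1,s}_{\loc}(\Omega\setminus E)$ and $v,Dv\in L^s_{\loc}(\Omega)$, then $v\in W^{1,s}_{\loc}(\Omega)$. This holds because almost every line parallel to a coordinate axis misses $E$.

\smallskip\noindent
(F3) \emph{De Giorgi's theorem} \cite[Chapter 7]{gi}. Suppose that a scalar function $v\in W^{1,p}_{\loc}(B_1)\cap L^q(B_1)$ satisfies
\[
\int\eta^p|D(\pm v-l)_+|^p\le c_0\int|D\eta|^p(\pm v-l)_+^p
\]
for both signs, all $l\in\R$ and all non-negative $\eta\in C^1_c(B_1)$. Then
\begin{equation}\label{dg}
\|v\|_{C^{0,\kappa}(B_{1/2})}\le c(n,p,q,c_0)\|v\|_{L^q(B_1)},
\end{equation}
with $\kappa=\kappa(n,p,c_0)\in(0,1)$. We always take for $c_0=c_0(p,\nu,L)$ the constant in \eqref{cacc}.

\smallskip\noindent
(F4) \emph{Lewis' theorem on very weak solutions} \cite{le}; see also \cite{iwsb}. Under \eqref{A} there is $\eps_0=\eps_0(\data)\in(0,\min\{1,p-1\})$ such that every distributional solution $u\in W^{1,p-\eps_0}_{\loc}(\Omega)$ of \eqref{eq} belongs to $W^{1,p}_{\loc}(\Omega)$.

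\section{Gauges and Hausdorff measures}\label{sec:haus}
Let $\omega$ be a gauge and let $h$ be given by \eqref{h}. We set
\[
\HH^h(E):=\lim_{\delta\to0}\inf\Big\{\sum_jh(r_j): E\subset\bigcup_jB_{r_j}(x_j),\ r_j\le\delta\Big\}.
\]
Since $h(r)/r^{n-1}=(\omega(r)/r)^{p-1}$ is non-increasing, $h$ is continuous and
\begin{equation}\label{doub}
h(tr)\le t^{n-1}h(r)\quad(1\le t\le 1/r),\qquad h(r)\ge h(1)r^{n-1}.
\end{equation}
In particular, $\HH^h(E)=0$ implies $\HH^{n-1}(E)=0$. The next lemma is a form of the familiar fact that economical covers satisfy a packing condition.

\begin{lemma}\label{cover}
Let $K$ be compact with $\HH^h(K)=0$, and let $\delta>0$. Then $K$ is covered by finitely many balls $B_j=B_{r_j}(x_j)$, with $x_j\in K$ and $r_j\le1$, such that $\sum_jh(r_j)<\delta$ and
\begin{equation}\label{pack}
\sum_{j:\,B_j\subset B_r(x)}h(r_j)\le h(r)\qquad\text{for all }x\in K,\ 0<r\le1 .
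\end{equation}
\end{lemma}
\begin{proof}
By compactness and \eqref{doub} there are finite covers with all the stated properties except possibly \eqref{pack}. Among them choose one with the least number of balls. Suppose that \eqref{pack} fails for some $B_r(x)$. Since $h$ is non-decreasing, $B_r(x)$ must contain at least two balls of the cover. Replacing all the balls it contains by $B_r(x)$ decreases both their number and the sum, which is a contradiction.
\end{proof}

\begin{lemma}\label{reg}
Let $e\colon(0,1]\to[0,\infty)$ be bounded with $e(0+)=0$, and let $\sigma\in(0,1)$. There is a non-decreasing gauge $\omega\ge e$ such that $\omega(0+)=0$ and $\omega(r)/r^\sigma$ is non-increasing.
\end{lemma}
\begin{proof}
Take $\omega(r):=r^\sigma+\sup_{0<t\le1}e(t)\min\{1,(r/t)^\sigma\}$. The function $h$ is non-decreasing because $p\le n$.
\end{proof}

We also need two classical sources of measures.

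\begin{lemma}\label{frost}
Let $K\subset\R^n$ be compact.
\begin{itemize}
\item[(i)] If $\HH^h(K)>0$, then $K$ supports a measure $\mu\ne0$ with $\mu(B_r)\le h(r)$ for all balls of radius $r\le1$.
\item[(ii)] If $K$ is not $\sigma$-finite for $\HH^{n-p}$, then $K$ supports a finite measure $\mu\neq0$ such that $\sup_x r^{p-n}\mu(B_r(x))\to0$ as $r\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
If $h(0+)=0$, part (i) is Frostman's lemma \cite[Section II]{cab}. Otherwise take a multiple of a Dirac mass. For (ii) with $p<n$, a theorem of Besicovitch and Rogers \cite{ro} provides a continuous increasing function $g$ with $g(r)/r^{n-p}\to0$ and $\HH^g(K)>0$, and we apply Frostman's lemma to $g$. If $p=n$, then $K$ is uncountable, and any non-atomic probability measure on $K$ will do.
\end{proof}

\section{Energy estimates and problems with measure data}\label{sec:energy}

\subsection{Equations}\label{ssec:eq}
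In this subsection $N=1$ and $q>p-1$ is fixed. We call $\phi\in C^1([0,\infty))$ \emph{admissible} if it is bounded and concave, $\phi(0)=0$, $\phi'>0$, and
\[
G_\phi(t):=\phi(t)^p\phi'(t)^{1-p}\le C_\phi(1+t)^q
\]
for some constant $C_\phi$. The basic example is
\begin{equation}\label{phig}
\phi_\gamma(t):=\int_0^t(1+\tau)^{-1-\gamma}\,{\rm d}\tau,\qquad \gamma>0,\quad(1+\gamma)(p-1)\le q .
\end{equation}

Let $v\in W^{1,p}_{\loc}(U)$ solve $-\diver A(x,Dv)=f$ with $f$ bounded, and let $\zeta\ge0$ be Lipschitz with compact support in $U$. Let $w$ be either $|v|$ or $(\pm v-l)_+$. Testing with $\zeta^p\phi(|v|)\sgn v$ or with $\pm\zeta^p\phi(w)$, respectively, and using \eqref{A}, we get
\begin{equation}\label{test}
\nu\int\zeta^p\phi'(w)|Dw|^p\le pL\int(\zeta|Dw|)^{p-1}\phi(w)|D\zeta|+\|\phi\|_\infty\int\zeta^p|f| .
\end{equation}
By Young's inequality,
\begin{equation}\label{cacc}
\int\zeta^p\phi'(w)|Dw|^p\le c_0\int|D\zeta|^pG_\phi(w)+\frac2\nu\|\phi\|_\infty\int\zeta^p|f|,
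\end{equation}
with $c_0=c_0(p,\nu,L)$. Without their last term, these inequalities improve themselves by finitely many steps of Moser's iteration.

\begin{lemma}\label{boot}
Let $0\le w\in L^q_{\loc}(U)$ be such that $\min\{w,k\}\in W^{1,p}_{\loc}(U)$ for every $k$. Suppose that
\begin{equation}\label{hyp}
\int\eta^p\phi'(w)|Dw|^p\le c_0\int|D\eta|^pG_\phi(w)
\end{equation}
for all admissible $\phi$ and all non-negative $\eta\in C^1_c(U)$. Then $w\in W^{1,p}_{\loc}(U)$, and $\int\eta^p|Dw|^p\le c_0\int|D\eta|^pw^p$ for all such $\eta$.
\end{lemma}
\begin{proof}
Put $b:=\min\{1,q-p+1\}$ and $\gamma:=b/(p-1)$. For $\beta\in[b,1]$ and $k>0$ define $\phi$ by $\phi(0)=0$ and
\[
\phi'(t)=(1+t)^{\beta-1}\min\Big\{1,\Big(\frac{1+k}{1+t}\Big)^{\beta+\gamma}\Big\}.
\]
Then $\phi$ is concave and $\phi(t)\le c(1+\min\{t,k\})^\beta$, with $c$ independent of $k$. Therefore
\[
G_\phi(t)\le c(1+t)^{p-1+\beta}\ \text{ for }t\le k,\qquad G_\phi(t)\le c(1+k)^{\beta-b}(1+t)^{p-1+b}\ \text{ for }t>k .
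\]
So $\phi$ is admissible, and $G_\phi(t)\le c(1+t)^{p-1+\beta}$ for all $t$, uniformly in $k$.

Suppose that $w\in L^{p-1+\beta}_{\loc}(U)$, as is the case for $\beta=b$. Letting $k\to\infty$ in \eqref{hyp} gives $(1+w)^{\beta-1}|Dw|^p\in L^1_{\loc}(U)$. Hence $(1+w)^{(p-1+\beta)/p}\in W^{1,p}_{\loc}(U)$. By Sobolev's inequality, $w\in L^{(p-1+\beta)n/(n-1)}_{\loc}(U)$. After finitely many repetitions we reach $\beta=1$, and then $w\in W^{1,p}_{\loc}(U)$. For $\beta=1$ we have $\phi'=1$ and $G_\phi(t)=t^p$ on $[0,k]$, so the last assertion follows by dominated convergence as $k\to\infty$.
\end{proof}

\subsection{Systems}
For a general system, bounded functions of $u$ are not useful test functions. The following estimate replaces \eqref{test}. Note that $\zeta$ is arbitrary, and that the constant does not depend on its gradient.

\begin{lemma}\label{sys}
Assume \eqref{A}, with $N\ge1$. There is $\eps=\eps(\data)\in(0,\eps_0]$ such that, with
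\begin{equation}\label{expo}
s:=p-\eps,\qquad q_0:=\frac{2np}{\eps},\qquad\sigma_0:=\frac{\eps}{2(p-1)},
\end{equation}
the following holds. If $u$ solves \eqref{eq} in $U$ and $\zeta\ge0$ is Lipschitz with compact support in $U$, then
\begin{equation}\label{syst}
\int(\zeta|Du|)^s\le c\int(\zeta|Du|)^{p-1}|D\zeta|+c\int|u|^s|D\zeta|^s+c\int_{\{\zeta>0\}}(1+|u|^{q_0}),
\end{equation}
where $c=c(\data)$.
\end{lemma}
\begin{proof}
Let $0<\eps\le\min\{\eps_0,\frac12,\frac{p-1}2\}$, to be fixed at the end. Until then, all constants are independent of $\eps$. Put $S:=\{\zeta>0\}$, $v:=\zeta u\in W^{1,p}(\R^n)$, and
\[
f:=\zeta|Du|,\qquad \mathcal F:=\int f^{p-1}|D\zeta|,\qquad R:=\int|u|^s|D\zeta|^s+\int_S(1+|u|^{q_0}).
\]
We may assume that $R<\infty$. On $S$ define
\[
g:=\max\{\mathcal M|Dv|,\ |u|^{2/\eps},\ 1\}.
\]
Since $s\in[\frac{p+1}2,p]$ and $2s/\eps\le q_0$, the maximal theorem gives
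\begin{equation}\label{max}
\int_Sg^s\le c\Big(\int f^s+R\Big).
\end{equation}

\smallskip\noindent\emph{Step 1: the test function.}
Fix $\lambda\ge1$ and let $S_\lambda:=\{x\in S:g(x)\le\lambda\}$. We use the standard inequality
\[
|v(x)-v(y)|\le c|x-y|\big(\mathcal M|Dv|(x)+\mathcal M|Dv|(y)\big),
\]
valid outside a null set. It shows that there is a $c\lambda$-Lipschitz map $\hat v$ on $\R^n$ with $\hat v=v$ a.e.\ on $S_\lambda$. Let $v_\lambda(x)$ be the nearest point to $\hat v(x)$ in the closed ball of $\R^N$ with centre $0$ and radius $\lambda^{\eps/2}\zeta(x)$. The nearest point is a $1$-Lipschitz function of both the point and the radius. Thus $v_\lambda$ is Lipschitz and
\begin{equation}\label{vl}
|v_\lambda|\le\lambda^{\eps/2}\zeta,\qquad |Dv_\lambda|\le c\lambda+c\lambda^{\eps/2}|D\zeta|\quad\text{a.e.}
\end{equation}
On $S_\lambda$ we have $|u|\le\lambda^{\eps/2}$. Hence, a.e.\ on $S_\lambda$,
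\[
v_\lambda=v,\qquad Dv_\lambda=\zeta Du+u\otimes D\zeta .
\]
By the first bound in \eqref{vl}, the map $\zeta^{p-1}v_\lambda$ is Lipschitz, also when $p<2$. Its support is a compact subset of $U$, so we may use it to test \eqref{eq}.

The term in which the derivative falls on $\zeta^{p-1}$ is at most $c\lambda^{\eps/2}\mathcal F$ in absolute value. Moreover,
\[
\zeta^{p-1}A(x,Du)\cdot Dv_\lambda\ge
\begin{cases}
\nu f^p-L\lambda^{\eps/2}f^{p-1}|D\zeta| &\text{a.e. on }S_\lambda,\\
-cf^{p-1}(\lambda+\lambda^{\eps/2}|D\zeta|)&\text{a.e. on }S\setminus S_\lambda .
\end{cases}
\]
We conclude that
\begin{equation}\label{level}
\int_{S_\lambda}f^p\le c\lambda\int_{S\setminus S_\lambda}f^{p-1}+c\lambda^{\eps/2}\mathcal F .
\end{equation}

\smallskip\noindent\emph{Step 2: integration in $\lambda$.}
Multiply \eqref{level} by $\eps\lambda^{-1-\eps}$ and integrate over $(1,\infty)$. Since $g\ge1$, Fubini's theorem gives
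\[
\int_Sf^pg^{-\eps}\le c\eps\int_Sf^{p-1}g^{1-\eps}+c\mathcal F\le c\eps\Big(\int f^s+R\Big)+c\mathcal F .
\]
In the last step we used $f^{p-1}g^{1-\eps}\le f^s+g^s$ and \eqref{max}. For $\delta\in(0,1)$, distinguishing the cases $f\ge\delta g$ and $f<\delta g$ shows that
\[
f^s\le\delta^{-1}f^pg^{-\eps}+\delta g^s .
\]
We take $\delta=\sqrt\eps$ and use \eqref{max} again to obtain
\[
\int f^s\le c\sqrt\eps\Big(\int f^s+R\Big)+\frac{c}{\sqrt\eps}\mathcal F .
\]
The integral $\int f^s$ is finite. Choosing $\eps$ so that $c\sqrt\eps\le1/2$ gives \eqref{syst}.
\end{proof}

From now on $\eps$, $s$, $q_0$ and $\sigma_0$ are those of Lemma~\ref{sys}. Note that $s>\max\{1,p-1\}$ and $\sigma_0\le 1/4$. For every $q\ge q_0$ we have
\begin{equation}\label{arith}
n-s-\frac{ns}q\ge n-p+\frac\eps2=n-p+\sigma_0(p-1).
\end{equation}

\subsection{Proof of Theorem \ref{T3}}
We begin with a decay estimate. Its proof uses only the inequalities \eqref{cacc}, so no monotonicity is needed.

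\begin{lemma}\label{decay}
Let $N=1$ and $p-1<q<q^*$. There is $c_*=c_*(\data,q)$ with the following property. For every $\tau\in(0,1/2)$ there is $c_\tau=c_\tau(\data,q,\tau)$ such that, whenever $v\in W^{1,p}(B_r)$ solves $-\diver A(x,Dv)=f$ with $f$ bounded and $A$ satisfying \eqref{A},
\[
\osc_q(v,B_{\tau r})\le c_*\tau^\kappa\osc_q(v,B_r)+c_\tau\Big(r^{p-n}\int_{B_r}|f|\Big)^{\frac1{p-1}} .
\]
\end{lemma}
\begin{proof}
Let $c_*$ be a constant to be specified below, and suppose that the assertion fails for some $\tau$. We have $\osc_q(v,B_{\tau r})\le\tau^{-n/q}\osc_q(v,B_r)$. Hence, using \eqref{scale}, we find solutions $v_k$ on $B_1$, for fields satisfying \eqref{A} and right-hand sides $f_k$, such that
\begin{equation}\label{contra}
\int_{B_1}|v_k|^q=|B_1|,\qquad\|f_k\|_{L^1(B_1)}\to0,\qquad\osc_q(v_k,B_\tau)>c_*\tau^\kappa .
\end{equation}

Apply \eqref{cacc} to $(\pm v_k)_+$ with the function $\phi_\gamma$ of \eqref{phig}, where $\gamma<p-1$ is small. It follows that $(1+(\pm v_k)_+)^{(p-1-\gamma)/p}$ is bounded in $W^{1,p}_{\loc}(B_1)$. Since $q<q^*$, for $\gamma$ small enough Sobolev's inequality bounds $v_k$ in $L^{\bar q}_{\loc}(B_1)$ for some $\bar q>q$. By Rellich's theorem, a subsequence converges a.e.\ and in $L^q_{\loc}(B_1)$ to a function $v$ with $\int_{B_1}|v|^q\le|B_1|$.

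Fix a sign, a level $l\in\R$ and an admissible $\phi$. Put $w_k:=(\pm v_k-l)_+$, $w:=(\pm v-l)_+$ and $\Gamma(t):=\int_0^t(\phi')^{1/p}$. By H\"older's inequality, $\Gamma(t)^p\le\|\phi\|_\infty t^{p-1}$. Together with \eqref{cacc}, this shows that $\Gamma(w_k)$ is bounded in $W^{1,p}_{\loc}(B_1)$, so it converges weakly to $\Gamma(w)$. In particular, the truncations of $w$ belong to $W^{1,p}_{\loc}(B_1)$.

The left-hand side of \eqref{cacc} equals $\int\zeta^p|D\Gamma(w_k)|^p$, which is weakly lower semicontinuous. On the right-hand side, $G_\phi(w_k)\to G_\phi(w)$ in $L^1_{\loc}(B_1)$, and the last term tends to zero. Thus $w$ satisfies \eqref{hyp}.

By Lemma~\ref{boot}, $v$ satisfies the hypotheses of (F3). Hence $\osc_q(v,B_\tau)\le c_1\tau^\kappa$, with $c_1=c_1(\data,q)$. For $c_*:=2c_1$ this contradicts \eqref{contra}, because $v_k\to v$ in $L^q(B_\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
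\emph{Step 1: approximation.}
Let $\mu_k$ be standard mollifications of $\mu$, with supports contained in $\Omega$ and shrinking to $K$. They have mass $\mu(K)$ and satisfy $\mu_k(B_r)\le h(r)$ for $r\le1$. By the Browder--Minty theorem there are $u_k\in W^{1,p}_0(\Omega)$ with $-\diver A(x,Du_k)=\mu_k$.

Testing with $T_tu_k:=\max\{-t,\min\{u_k,t\}\}$ gives
\[
\nu\int_\Omega|DT_tu_k|^p\le t\mu(K).
\]
By Sobolev's inequality, for every $\bar q<q^*$ we have $|\{|u_k|>t\}|\le ct^{-\bar q}$, uniformly in $k$. Applying Rellich's theorem to the truncations, we find a subsequence that converges a.e.\ and in $L^q(\Omega)$ to some function $u$.

\smallskip\noindent\emph{Step 2: the oscillation bound.}
Fix $\tau\in(0,1/2)$ with $c_*\tau^\kappa\le\tau^\sigma/2$. Let $\Omega'\Subset\Omega$, $x\in\Omega'$ and $r_0:=\min\{1,\dist(\Omega',\partial\Omega)\}$. Put
\[
e_k(r):=\frac{\osc_q(u_k,B_r(x))}{\omega(r)} .
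\]
We have $\omega(\tau r)\ge\tau^\sigma\omega(r)$ and $r^{p-n}\mu_k(B_r(x))\le\omega(r)^{p-1}$. So Lemma~\ref{decay} gives
\[
e_k(\tau r)\le\tfrac12e_k(r)+c_\tau\tau^{-\sigma}\qquad\text{for }0<r\le r_0 .
\]
By Step 1, $e_k$ is bounded on $[\tau r_0,r_0]$, uniformly in $k$ and $x$. Iterating, we see that the same is true on $(0,r_0]$. Letting $k\to\infty$ gives $u\in\mathcal L^{q,\omega}_{\loc}(\Omega)$.

\smallskip\noindent\emph{Step 3: the equation.}
On any open set compactly contained in $\Omega\setminus K$, the function $u_k$ solves \eqref{eq} for large $k$. By (F3) and Caccioppoli's inequality, $u_k$ is locally bounded in $W^{1,p}(\Omega\setminus K)$, uniformly for large $k$. Along a subsequence, locally in $\Omega\setminus K$,
\[
u_k\to u\ \text{ in }L^p,\qquad Du_k\rightharpoonup Du\ \text{ in }L^p,\qquad A(x,Du_k)\rightharpoonup a\ \text{ in }L^{p/(p-1)},
\]
and $\diver a=0$. For $0\le\eta\in C_c^\infty(\Omega\setminus K)$ and large $k$,
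\[
\int\eta A(x,Du_k)\cdot Du_k=-\int u_kA(x,Du_k)\cdot D\eta\longrightarrow-\int u\,a\cdot D\eta=\int\eta\,a\cdot Du .
\]
By \eqref{mon}, it follows that $\int\eta(a-A(x,Z))\cdot(Du-Z)\ge0$ for every $Z\in L^p_{\loc}(\Omega\setminus K)$. Taking $Z=Du+tY$ and letting $t\to0^\pm$ gives $a=A(x,Du)$. So $u$ is a solution in $\Omega\setminus K$.

Finally, if $\varphi=1$ near $K$, then $\int A(x,Du_k)\cdot D\varphi=\mu(K)$ for large $k$. The support of $D\varphi$ is a compact subset of $\Omega\setminus K$, so \eqref{flux} follows in the limit.
\end{proof}

\section{Removable sets}\label{sec:rem}

\subsection{Auxiliary results}
The main step is the construction of cut-off functions across which the total flux is small.

\begin{proposition}\label{key}
Let the assumptions of Theorem \ref{T2} hold, in case \textup{(a)} or \textup{(b)}. Suppose in addition that there are $m>0$ and $r_0\in(0,1]$ such that
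\begin{equation}\label{unif}
\osc_q(u,B_r(x))\le m\,\omega(r)\qquad\text{whenever }x\in E,\ r<r_0,\ B_r(x)\Subset\Omega .
\end{equation}
Let $\eta\in C^1_c(\Omega)$ with $0\le\eta\le1$. Then there are Lipschitz functions $\chi^{(k)}\colon\R^n\to[0,1]$, each vanishing near $E\cap\supp\eta$, such that $|\{\chi^{(k)}<1\}|\to0$ and
\begin{equation}\label{small}
\int(\eta\chi^{(k)}|Du|)^{p-1}|D\chi^{(k)}|\to0 .
\end{equation}
In case \textup{(b)} we also have
\begin{equation}\label{small2}
\int_{\supp\eta}|u|^s|D\chi^{(k)}|^s\to0 .
\end{equation}
\end{proposition}
\begin{proof}
Put $K:=E\cap\supp\eta$. We may assume that $K\ne\emptyset$. Choose $\rho>0$ with
\[
6\rho<\min\{r_0,\dist(K,\partial\Omega)\},\qquad\rho\|D\eta\|_\infty\le1 .
\]
Let $0<\delta\le h(\rho)$, and let $B_j=B_{r_j}(x_j)$, $1\le j\le J$, be the cover given by Lemma~\ref{cover}. We order it so that $r_1\le\dots\le r_J$. Since $h(r_j)<\delta$, every radius is less than $\rho$. In this proof, constants $c$ depend only on $\data$ and $q$ unless otherwise stated.

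\smallskip\noindent\emph{Step 1: the cut-off function and the fluxes.}
Define
\[
\chi_j(x):=\min\Big\{1,\Big(\frac{|x-x_j|}{r_j}-1\Big)_+\Big\},\qquad\chi:=\min_j\chi_j .
\]
Then $\chi=0$ near $K$ and $\chi=1$ outside $\bigcup_j2B_j$. At almost every point, $D\chi$ equals one of the $D\chi_j$. Hence
\begin{equation}\label{dchi}
|D\chi|\le\max_j\,r_j^{-1}1_{2B_j}\qquad\text{a.e.}
\end{equation}
The function $\eta\chi$ has compact support in $\Omega\setminus E$, so the numbers
\[
a_j:=\frac1{r_j}\int_{2B_j}(\eta\chi|Du|)^{p-1}
\]
are finite. Put
\[
\lambda_j:=3m\,\omega(r_j),\qquad H_j:=\lambda_j^{p-1}r_j^{n-p}=(3m)^{p-1}h(r_j),
\]
and let
\[
I_j:=\{i<j:2B_i\cap3B_j\ne\emptyset\}
\]
be the set of indices of the smaller balls near $B_j$. If $i\in I_j$, then $B_i\subset6B_j$. By \eqref{pack} and \eqref{doub},
\begin{equation}\label{pack2}
\sum_{i\in I_j}H_i\le6^{n-1}H_j .
\end{equation}

\smallskip\noindent\emph{Step 2: a sublinear estimate.}
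We claim that there is $\vartheta\in(0,1)$, depending only on $\data$, such that
\begin{equation}\label{sub}
\frac{a_j}{H_j}\le c\Big(1+\sum_{i\in I_j}\frac{a_i}{H_j}\Big)^{\vartheta}\qquad\text{for every }j .
\end{equation}
Fix $j$. By \eqref{unif}, $\osc_q(u,3B_j)\le m\,\omega(3r_j)\le\lambda_j$. We apply \eqref{scale} with $x_0=x_j$, $r=r_j$, $\lambda=\lambda_j$, and with $\xi$ realizing this oscillation. We keep the same names for the rescaled functions and balls. Now $B_j$ is the unit ball, $B_i$ has radius $\rho_i:=r_i/r_j$, and each flux $a_i$ becomes $a_i/H_j$. Moreover, $|D\eta|\le1$ and
\begin{equation}\label{norm}
\int_{3B_j}|u|^q\le c .
\end{equation}

Let $\theta(y):=\min\{1,(3-|y|)_+\}$ and $\zeta:=\theta\eta\chi$. The support of $\zeta$ is a compact subset of the open set where $u$ is a solution. The balls with index $i\ge j$ have $\rho_i\ge1$, so \eqref{dchi} gives
\begin{equation}\label{dzeta}
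|D\zeta|\le 1_{3B_j}\Big(3+\max_{i\in I_j}\rho_i^{-1}1_{2B_i}\Big)\qquad\text{a.e.},
\end{equation}
where the maximum of an empty family is $0$. Put
\[
X:=\int(\zeta|Du|)^{p-1},\qquad\Sigma:=\sum_{i\in I_j}\frac{a_i}{H_j}.
\]
Since $\theta=1$ on $2B_j$, we have $a_j/H_j\le X$. Since $\zeta\le\eta\chi$, \eqref{dzeta} implies
\begin{equation}\label{XS}
\int(\zeta|Du|)^{p-1}|D\zeta|\le3X+\Sigma .
\end{equation}

In case (a), take $\phi=\phi_\gamma$ from \eqref{phig} with $(1+\gamma)(p-1)=q$. By H\"older's inequality and \eqref{norm},
\[
X\le\Big(\int\zeta^p\phi'(|u|)|Du|^p\Big)^{\frac{p-1}p}\Big(\int_{3B_j}(1+|u|)^q\Big)^{\frac1p}\le c\Big(\int\zeta^p\phi'(|u|)|Du|^p\Big)^{\frac{p-1}p}.
\]
As $\phi\le1/\gamma$, inequalities \eqref{test} and \eqref{XS} give $X\le c(X+\Sigma)^{(p-1)/p}$.

In case (b), we first estimate the middle term on the right of \eqref{syst}. By \eqref{dzeta}, H\"older's inequality, \eqref{norm} and \eqref{arith},
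\begin{align*}
\int|u|^s|D\zeta|^s&\le c+c\sum_{i\in I_j}\rho_i^{-s}\int_{2B_i\cap3B_j}|u|^s\\
&\le c+c\sum_{i\in I_j}\rho_i^{\,n-s-ns/q}\le c+c\sum_{i\in I_j}\rho_i^{\,n-p+\sigma_0(p-1)} .
\end{align*}
Since $\omega(r)/r^{\sigma_0}$ is non-increasing, $\rho_i^{\,n-p+\sigma_0(p-1)}\le H_i/H_j$. So the last sum is bounded, by \eqref{pack2}. The last term of \eqref{syst} is bounded by \eqref{norm}, because $q\ge q_0$. Lemma~\ref{sys} and \eqref{XS} now give
\[
X\le c\Big(\int(\zeta|Du|)^s\Big)^{\frac{p-1}s}\le c(1+X+\Sigma)^{\frac{p-1}s}.
\]

In both cases, $X\le c(1+X+\Sigma)^\vartheta$ with $\vartheta<1$, and $X$ is finite. If $X\ge1+\Sigma$, this gives $X\le c$. Otherwise it gives $X\le c(1+\Sigma)^\vartheta$. This proves \eqref{sub}.

\smallskip\noindent\emph{Step 3: induction on the radii.}
Let $c$ be the constant in \eqref{sub}. Since $\vartheta<1$, there is $\Lambda=\Lambda(\data,q)$ with $c(1+6^{n-1}\Lambda)^\vartheta\le\Lambda$. We claim that
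\begin{equation}\label{growth}
a_j\le\Lambda H_j\qquad\text{for every }j .
\end{equation}
Suppose that this holds for all indices $i<j$; for $j=1$ there is nothing to assume. Then $\sum_{i\in I_j}a_i\le6^{n-1}\Lambda H_j$ by \eqref{pack2}, and \eqref{sub} gives \eqref{growth} for $j$.

\smallskip\noindent\emph{Step 4: conclusion.}
We return to the original variables. By \eqref{dchi} and \eqref{growth},
\[
\int(\eta\chi|Du|)^{p-1}|D\chi|\le\sum_ja_j\le\Lambda(3m)^{p-1}\delta .
\]
By \eqref{doub}, $|\{\chi<1\}|\le c\sum_jr_j^n\le c\delta/h(1)$. In case (b), H\"older's inequality, \eqref{arith} and the bound $\omega(r)\ge\omega(1)r^{\sigma_0}$ give
\[
\int_{\supp\eta}|u|^s|D\chi|^s\le c\|u\|_{L^q(\supp\eta)}^s\sum_jr_j^{\,n-s-ns/q}\le c\|u\|_{L^q(\supp\eta)}^s\frac{\delta}{h(1)} .
\]
It remains to let $\delta$ tend to $0$ along a sequence.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
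We first assume \eqref{unif}, and remove this assumption in the last step. Recall that $\HH^{n-1}(E)=0$. Given $\eta\in C^1_c(\Omega)$ with $0\le\eta\le1$, let $\chi^{(k)}$ be as in Proposition~\ref{key} and put $\zeta_k:=\eta\chi^{(k)}$. Passing to a subsequence, we may assume that $\chi^{(k)}\to1$ a.e.

\smallskip\noindent\emph{Step 1: integrability of the gradient in case \textup{(a)}.}
Let $\phi$ be admissible. We use \eqref{test} in $\Omega\setminus E$, with $w=|u|$ and $\zeta=\zeta_k$. We bound $|D\zeta_k|$ by $|D\eta|+|D\chi^{(k)}|$ and apply Young's inequality only to the term with $|D\eta|$. This gives
\[
\int\zeta_k^p\phi'(w)|Dw|^p\le c_0\int|D\eta|^pG_\phi(w)+c\|\phi\|_\infty\int(\zeta_k|Du|)^{p-1}|D\chi^{(k)}| .
\]
By \eqref{small} and Fatou's lemma, \eqref{hyp} holds for this $\eta$. By homogeneity, it holds for every non-negative $\eta\in C^1_c(\Omega)$. Its right-hand side is finite, so by (F2) the truncations of $w$ belong to $W^{1,p}_{\loc}(\Omega)$. Lemma~\ref{boot} gives $|u|\in W^{1,p}_{\loc}(\Omega)$. Since $|Du|=|Dw|$ a.e., another application of (F2) gives $u\in W^{1,p}_{\loc}(\Omega)$.

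\smallskip\noindent\emph{Step 2: integrability of the gradient in case \textup{(b)}.}
We apply Lemma~\ref{sys} in $\Omega\setminus E$ with $\zeta=\zeta_k$. By \eqref{small}, \eqref{small2} and the assumption $u\in L^q_{\loc}(\Omega)$,
\[
\int(\zeta_k|Du|)^s\le C+C\int(\zeta_k|Du|)^{p-1},
\]
with $C$ independent of $k$. As $s>p-1$, the left-hand side is bounded. Fatou's lemma gives $Du\in L^s_{\loc}(\Omega)$, and (F2) gives $u\in W^{1,s}_{\loc}(\Omega)$.

\smallskip\noindent\emph{Step 3: the equation.}
In both cases we now know that $A(x,Du)\in L^1_{\loc}(\Omega)$. Let $\varphi\in C_c^\infty(\Omega,\R^N)$, and choose $\eta$ equal to $1$ on $\supp\varphi$. The map $(\chi^{(k)})^p\varphi$ is Lipschitz and has compact support in $\Omega\setminus E$. Testing with it gives
\[
\Big|\int(\chi^{(k)})^pA(x,Du)\cdot D\varphi\Big|\le pL\|\varphi\|_\infty\int(\zeta_k|Du|)^{p-1}|D\chi^{(k)}|\longrightarrow0 .
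\]
Hence $u$ satisfies \eqref{eq} in $\Omega$ in the sense of distributions. In case (a) this shows that $u$ is a solution. In case (b) we have $s\ge p-\eps_0$, so (F4) gives $u\in W^{1,p}_{\loc}(\Omega)$, and again $u$ is a solution.

\smallskip\noindent\emph{Step 4: the pointwise hypothesis.}
Now assume only \eqref{point}. Let $Z\subset E$ be the set of points of $\Omega$ that have no neighbourhood in which $u$ is a solution. It is relatively closed, and $u$ is a solution in $\Omega\setminus Z$. For $k\ge1$ let $Z_k$ be the set of $x\in Z$ such that
\[
\osc_q(u,B_r(x))\le k\,\omega(r)\qquad\text{for all }r<\min\{1/k,\dist(x,\partial\Omega)\} .
\]
Each $Z_k$ is closed in $Z$, because translations are continuous in $L^q$. By \eqref{point}, $Z=\bigcup_kZ_k$.

If $Z\ne\emptyset$, Baire's theorem provides an index $k$ and an open set $U\subset\Omega$ with $\emptyset\ne Z\cap U\subset Z_k$. Then \eqref{unif} holds with $U$ and $Z\cap U$ in place of $\Omega$ and $E$. By Steps 1--3, $u$ is a solution in $U$, which contradicts $Z\cap U\neq\emptyset$. So $Z$ is empty. \qed

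\begin{proof}[Proof of Corollary \ref{cor}]
Sufficiency is contained in Theorem~\ref{T2}(a). Conversely, if $\HH^h(E)>0$, then $\HH^h(K)>0$ for some compact $K\subset E$, because $E$ is $\sigma$-compact. Lemma~\ref{frost}(i) and Theorem~\ref{T3} give $u\in\mathcal L^{q,\omega}_{\loc}(\Omega)$ that is a solution in $\Omega\setminus E$. By \eqref{flux}, it is not a solution in $\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
(i) Let $u\in\BMO_{\loc}(\Omega)$ be a solution in $\Omega\setminus E$, where $\HH^{n-p}(E)=0$. By (F1), \eqref{point} holds with $q=q_0$ and $\omega\equiv1$. For this gauge $h(r)=r^{n-p}$, and Theorem~\ref{T2}(b) applies.

Next, let $u\in\VMO_{\loc}(\Omega)$ be a solution in $\Omega\setminus E$, where $E$ has $\sigma$-finite $\HH^{n-p}$-measure. Fix an open set $\Omega'\Subset\Omega$. By (F1) and Lemma~\ref{reg}, there is a gauge $\omega$ with $\omega(0+)=0$ and $\omega(r)/r^{\sigma_0}$ non-increasing, such that $\osc_{q_0}(u,B_r(x))\le\omega(r)$ for all $x\in\Omega'$ and all small $r$. Since $h(r)/r^{n-p}\to0$, every set of finite $\HH^{n-p}$-measure is $\HH^h$-null. Hence $\HH^h(E)=0$. By Theorem~\ref{T2}(b), $u$ is a solution in $\Omega'$, and therefore in $\Omega$.

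\smallskip
(ii) Let $N=1$, assume \eqref{mon}, and fix $q\in(p-1,q^*)$. If $\HH^{n-p}(E)>0$, Corollary~\ref{cor} with $\omega\equiv1$ shows that $E$ is not removable for $\mathcal L^{q,1}_{\loc}(\Omega)$. By (F1), this space is $\BMO_{\loc}(\Omega)$.

If $E$ is not $\sigma$-finite for $\HH^{n-p}$, then the same is true of some compact $K\subset E$. Let $\mu$ be the measure given by Lemma~\ref{frost}(ii). Apply Lemma~\ref{reg} with $\sigma=\kappa/2$ to
\[
e(r):=\sup_x\big(r^{p-n}\mu(B_r(x))\big)^{\frac1{p-1}} .
\]
The resulting gauge satisfies $\omega(0+)=0$ and $\mu(B_r)\le h(r)$. Theorem~\ref{T3} gives $u\in\mathcal L^{q,\omega}_{\loc}(\Omega)$ that is a solution in $\Omega\setminus E$ but not in $\Omega$. By (F1), $u\in\VMO_{\loc}(\Omega)$.

Finally, a scalar function $u$ solves \eqref{plap} in an open set if and only if the map $(u,0,\dots,0)$ does. So the scalar examples also prove necessity for the system \eqref{plap}. \qed

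\end{document}
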